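\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,hmarginratio=1:1]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conj*}{Hovey--Strickland Conjecture}
\newtheorem*{hope*}{Chai's Hope}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
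\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bS}{\mathbb S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\et}{\mathrm{et}}

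\title{The conjectures of Hovey--Strickland and Chai for closed subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the prime ideals of the Lubin--Tate ring that are invariant under an arbitrary closed subgroup $H$ of the Morava stabilizer group, at all heights and primes. Either the stabilizer of a prime acts on the corresponding subscheme through a finite group, or that subscheme is a component of a locus defined by height and by extra endomorphisms. For open $H$ this gives Chai's Hope, which was proved recently. We deduce that the Balmer spectrum of dualizable $K(n)$-local $E_n^{hH}$-modules is the image of an explicit space, and that it equals this space if $H$ is open modulo the center or $2p\ge n+\dim H$. This covers all $H$ and $p$ at height two, and it contains the Hovey--Strickland conjecture as the case of the full group.
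\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hopkins and Smith \cite{HopkinsSmith} showed that the thick subcategory generated by a finite $p$-local spectrum depends on a single invariant, its type. Hovey and Strickland \cite[Section 12]{HoveyStrickland} proposed the following counterpart for dualizable $K(n)$-local spectra.

\begin{conj*}
Every nonzero thick tensor-ideal of dualizable $K(n)$-local spectra is generated by the localization of a finite spectrum of type at most $n$.
\end{conj*}

Barthel, Heard, and Naumann \cite{BHN} proved this at height two. They also reduced the general case to a statement about the action of the Morava stabilizer group $\bG_n$ on the coefficient ring $E_0$ of Morava $E$-theory $E=E_n$, known as Chai's Hope. Both statements have now been proved at all heights, by Ma \cite{Ma} and in a preprint of OpenAI \cite{OpenAI}; Ma also reports an independent proof by N.~Li. The papers \cite{Ma,OpenAI} classify the primes of $E_0$ that are invariant under an \emph{open} subgroup of $\bG_n$.

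The $K(n)$-local sphere is the bottom of a Galois tower, whose stages are the spectra $E^{hH}$ of Devinatz and Hopkins \cite{DH} for \emph{closed} subgroups $H\subseteq\bG_n$. Write $\cC_H$ for the category of dualizable $K(n)$-local $E^{hH}$-modules. Its Balmer spectrum is a chain of $n+1$ points for $H=\bG_n$, and is all of $\Spec(E_0)$ for trivial $H$. This paper describes what happens in between.

Let $\cO_D$ be the endomorphism ring of the Honda formal group of height $n$, let $D=\cO_D[1/p]$, and let $I_h=(p,u_1,\dots,u_{h-1})$, with $I_0=0$. For a prime $\fp\subset E_0$, let $B(\fp)\subseteq D$ be the algebra spanned by the endomorphisms that lift to the universal deformation modulo $\fp$. We call $\fp$ \emph{special} if $V(\fp)$ is an irreducible component of the locus in some $V(I_h)$ over which a given subring of $\cO_D$ lifts. Finally, let $\Per_H$ be the set of finite $H$-orbits in $\Spec(E_0)$, with the Zariski topology.

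\begin{thma}[Corollary \ref{cor:periodic} and Theorem \ref{thm:spc}]
Let $n$ and $p$ be arbitrary, and let $H\subseteq\bG_n$ be a closed subgroup with Lie algebra $\fh\subseteq D$.
\begin{enumerate}
\item A prime $\fp$ has finite $H$-orbit if and only if either $\fh\subseteq B(\fp)$, or $\fp$ is special and $\fh$ normalizes $B(\fp)$.
\item Support defines a continuous surjection $\Per_H\to\Spc(\cC_H)$.
\item This map is a homeomorphism if $\fh\supseteq[D,D]$ or $2p\ge n+\dim H$. In particular, it is a homeomorphism for every $H$ if $4p\ge n^2+2n$, and hence for every $H$ and every $p$ at height two.
\end{enumerate}
\end{thma}

In the situation of (3), the thick tensor-ideals of $\cC_H$ correspond to the specialization-closed subsets of $\Per_H$. The case $H=\bG_n$ is the Hovey--Strickland Conjecture. We do not know whether the map in (2) is injective outside the range of (3). The bound on $p$ is needed only to realize modules by spectra, as in \cite[Theorem C]{BHN}; none of our arithmetic results restricts $p$.

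\subsection*{Special subschemes of Lubin--Tate space}

The statement that goes back to \cite{Chai96} is the following.

\begin{hope*}
The only primes of $E_0$ that are invariant under an open subgroup of $\bG_n$ are $I_0,\dots,I_n$.
\end{hope*}

Our main result removes the hypothesis of openness. A single automorphism of infinite order already forces a subscheme to be special.

\begin{thmb}[Theorems \ref{thm:charp} and \ref{thm:char0}]
Let $\fp\subset E_0$ be a prime whose stabilizer in $\bG_n$ acts on $E_0/\fp$ through an infinite group. Then $\fp$ is special. If $h$ is maximal with $I_h\subseteq\fp$, then
\[
\dim E_0/\fp=\frac{n-h}{\dim_{\Q_p}B(\fp)}.
\]
\end{thmb}

The hypothesis cannot be dropped: an open subgroup of the center fixes every prime. The theorem holds, with the same proof, over any perfect residue field containing $\F_{p^n}$. It has the following consequences.

\begin{thmc}[Corollaries \ref{cor:optimal} and \ref{cor:primeheight}]
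Let $H\subseteq\bG_n$ be closed, with Lie algebra $\fh$.
\begin{enumerate}
\item The ideals $I_h$ are the only primes with finite $H$-orbit if and only if $\fh\supseteq[D,D]$.
\item Suppose that $n$ is prime and that no positive power of $\gamma\in\cO_D^\times$ is central. Then $I_1,\dots,I_n$ are the only $\gamma$-invariant primes containing $p$.
\end{enumerate}
\end{thmc}

Thus every subgroup that is not open modulo the center has finite orbits other than the height ideals. Some of these come from special loci in characteristic $p$ whose endomorphism algebra is noncommutative.

\subsection*{Methods and earlier work}

The proofs in \cite{Ma,OpenAI} use all of $\cO_D$ to show that orbits are dense in their height strata. A one-parameter subgroup supplies only one direction at each point, and we obtain the others from monodromy. In characteristic $p$, we show that the formal completion of $V(\fp)$ at a generic point is stable under translation by a nonzero $p$-divisible subgroup of the Serre--Tate group. We then show that monodromy acts irreducibly on the $B(\fp)$-linear part of that group. In characteristic zero, we compare $V(\fp)$ with a component of its special fiber by means of the Gross--Hopkins period map.

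Several ideas are borrowed. Passing from a stabilizer to a formal subgroup follows Chai's rigidity theorem \cite{Chai08}, and rescaling a valuation for this purpose is also a step in \cite{Ma}. The action of infinitesimal automorphisms on deformation spaces is studied in \cite[Section 4]{CS}. Combining rigidity with the monodromy of $F$-isocrystals is the strategy of D'Addezio and van Hoften \cite{DvH} for Hecke orbits. Our irreducibility argument rests on work of de Jong \cite{dJ98} and Tsuzuki \cite{Tsuzuki}. For special subvarieties of the generic fiber in a different context, see Howe and Klevdal \cite{HK}. The reduction from topology to supports follows \cite{BHN}, and the use of sparseness follows \cite{Pstragowski,BHN}. We do not use the results of \cite{Ma,OpenAI}.

\section{Recollections on Lubin--Tate space}\label{sec:recollections}

\subsection{Endomorphisms and special primes}

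Let $k$ be a perfect field containing $\F_{p^n}$, let $X_0$ be the Honda formal group of height $n$ over $k$, and let $R=W(k)[[u_1,\dots,u_{n-1}]]$ be its deformation ring. Thus $R=E_0$ if $k=\F_{p^n}$. We regard the universal deformation $X$ as a $p$-divisible group over $\Spec R$. The group $\bS_n=\cO_D^\times$, which has finite index in $\bG_n$, acts $W(k)$-linearly on $R$. Each $g\in\bS_n$ comes with an isomorphism $\phi_g\colon X\to g^*X$ lifting $g$.

We use Drinfeld's rigidity lemma \cite[Lemma 1.1.3]{Katz} repeatedly. It says that along a nilpotent thickening on which $p$ is nilpotent, lifts of homomorphisms of $p$-divisible groups are unique, and $p^c$ times any homomorphism lifts, where $c$ depends only on the orders of nilpotence. In particular, given $a$ and $j$, every $g$ close to $1$ acts trivially on $R/I_n^a$, and $\phi_g$ is the identity of $X[p^j]$ modulo $I_n^a$.

For a subring $\cO\subseteq\cO_D$, let $J(\cO)\subset R$ be the smallest ideal modulo which all elements of $\cO$ lift to $X$; see \cite[Proposition 2.9]{RZ}.

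\begin{definition}
For a prime $\fp\subset R$, let $h(\fp)$ be the largest $h\le n$ with $I_h\subseteq\fp$. Put $\cO(\fp)=\End(X_{R/\fp})\subseteq\cO_D$ and $B(\fp)=\cO(\fp)[1/p]$. Let $\fs(\fp)\subseteq D$ be the Lie algebra of the stabilizer of $\fp$ in $\bS_n$. The prime $\fp$ is \emph{special} if it is a minimal prime of $I_{h(\fp)}+J(\cO(\fp))$.
\end{definition}

This agrees with the definition in the introduction. The elements of $\bS_n$ that act trivially on $R/\fp$ form the group $\cO(\fp)^\times$, whose Lie algebra is the division algebra $B(\fp)$. Hence $\fs(\fp)$ contains and normalizes $B(\fp)$, and the hypothesis of Theorem B says that $\fs(\fp)\ne B(\fp)$.

The algebra $B(\fp)$ acts on the Lie algebra of the generic fiber of $X_{R/\fp}$ if $h(\fp)=0$. Otherwise it acts on the rational Tate module of the \'etale part of that fiber. Therefore:
\begin{equation}\label{eq:constraint}
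\text{$B(\fp)$ is a field if $h(\fp)=0$, and $\dim_{\Q_p}B(\fp)$ divides $n-h(\fp)$ if $h(\fp)>0$.}
\end{equation}

\subsection{The period map}\label{ssec:period}

The following facts can be found in \cite{GH} and \cite[Chapter 5]{RZ}. Let $\cN$ be the contravariant Dieudonn\'e module of $X$ over $R$, with its connection and its Hodge line $\omega\subset\cN$. The Kodaira--Spencer map identifies the module $\Der(R)$ of continuous $W(k)$-derivations with $\Hom(\omega,\cN/\omega)$.

On the rigid generic fiber $\fX$ of $\Spf R$, the bundle $\cN$ is trivialized by its space $N_0$ of horizontal sections. The algebra $D$ acts on $N_0$. It does so on the right, but this has no effect on subalgebras, Lie subalgebras or centralizers, and we suppress it. The Hodge line defines the period map $\pi\colon\fX\to\mathbb P(N_0)$, which is \'etale, surjective and $\bS_n$-equivariant.

For $\xi\in D$, let $\delta_\xi=\lim_m(\exp(p^m\xi)-1)/p^m$ be the associated derivation of $\cO(\fX)$. By equivariance of $\pi$, it is, up to sign, the image of the horizontal section $\xi$ under the $R$-linear map
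\begin{equation}\label{eq:ks}
\End(\cN)\longrightarrow\Hom(\omega,\cN/\omega)\cong\Der(R).
\end{equation}

We write $\partial^{[I]}$ for the divided derivatives in the $u_i$. Let $\Pi\in\mathrm{GL}_n(\cO(\fX))$ express a basis of $N_0$ in terms of a basis of $\cN$. Then $\partial^{[I]}\Pi=C_I\Pi$ for matrices $C_I$ over $R[1/p]$. Since $\cN$ has a Frobenius structure, it is a convergent isocrystal. This means that, for the $p$-adic norm,
\begin{equation}\label{eq:convergent}
\|C_I\|\,\theta^{|I|}\to0\quad\text{for every }\theta<1.
\end{equation}

\subsection{Lie subalgebras of the division algebra}

\begin{lemma}\label{lem:lie}
Every Lie subalgebra of $D$ over $\Q_p$ is reductive. If $\fg\subset D$ is a nonabelian simple Lie subalgebra and $\Delta$ is the associative subalgebra it generates, then $\fg=[\Delta,\Delta]$.
\end{lemma}

\begin{proof}
The bracket of a Lie algebra with its radical acts nilpotently in every representation, and $D$ has no nonzero nilpotent elements. This proves the first claim. The absence of nilpotent elements also shows that the simply connected group with Lie algebra $\fg$ is anisotropic. By Kneser's theorem \cite[Theorem 6.5]{PR}, it is the restriction of scalars of $\mathrm{SL}_1(\Delta')$, for a central division algebra $\Delta'$ of some degree $d$ over a finite extension $F'/\Q_p$.

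Let $F$ be the center of $\Delta$ and $r$ its degree. The simple modules of $\Delta\otimes\overline\Q_p$ form a Galois orbit of $[F:\Q_p]$ distinct nontrivial irreducible representations of $\fg\otimes\overline\Q_p\cong\mathfrak{sl}_d^{\oplus[F':\Q_p]}$, each of dimension $r$. Their Tits algebra is $\Delta$. The Brauer class of a Tits algebra depends additively on the central character \cite[Theorem 27.7]{KMRT}, so the class of $\Delta$ is killed by $d$. Period equals index over $F$, so $r$ divides $d$.

A nontrivial irreducible representation of dimension at most $d$ is the standard representation of one factor, or its dual. Hence $r=d$. Since $\mathrm{SL}_1(\Delta')$ is an inner form, the Galois orbit contains exactly one such representation for each factor, so $[F:\Q_p]=[F':\Q_p]$. The two sides of the inclusion $\fg\subseteq[\Delta,\Delta]$ therefore have the same dimension.
\end{proof}

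\section{Dualizable modules and realizability of supports}\label{sec:topology}

In this section $k=\F_{p^n}$, and $H\subseteq\bG_n$ is closed.

\subsection{Supports}

The map $E^{hH}\to E$ is a descendable $K(n)$-local profinite $H$-Galois extension \cite[Corollary 3.2.10]{LZ}. Its $K(n)$-local Amitsur complex $A^\bullet$ has $\pi_*A^s=C(H^s,E_*)$, where $C$ denotes continuous functions. Dualizable $K(n)$-local $E$-modules are perfect \cite[Proposition 10.11]{Mathew}. So, exactly as in \cite[Section 5.1]{BHN}, descent gives
\begin{equation}\label{eq:descent}
\cC_H\simeq\Tot\Mod^\omega_{A^\bullet}.
\end{equation}
Moreover, base change $\cC_H\to\Mod_E^\omega$ detects tensor-nilpotence \cite[Proposition 3.26]{Mathew}. For $Y\in\cC_H$, let $\supp(Y)\subseteq\Spec E_0$ be the support of the homotopy groups of its base change. This set is closed and $H$-invariant.

The generic points of an $H$-invariant closed set have finite orbits. Hence the closed subsets of $\Per_H$ correspond bijectively to the $H$-invariant closed subsets of $\Spec E_0$, and $\Per_H$ is a Noetherian sober space.

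\begin{proposition}\label{prop:surjection}
Sending the orbit of $\fp$ to $\{Y:\fp\notin\supp Y\}$ defines a continuous surjection $\Per_H\to\Spc(\cC_H)$. It is a homeomorphism if, for every $\fp$ with finite orbit, $\bigcup_{g\in H}V(g\fp)$ is the support of an object.
\end{proposition}

\begin{proof}
We have $\Spc(\Mod_E^\omega)\cong\Spec E_0$, compatibly with supports \cite[Section 4.1]{BHN}. By \cite[Theorem 1.3]{Balmer}, the same formula therefore defines a continuous surjection $\Spec E_0\to\Spc(\cC_H)$. A prime $\fp$ lies in the same invariant closed sets as any generic point of the closure of its orbit, so the two have the same image. This proves the first claim. Under the additional hypothesis, every closed subset of $\Per_H$ is the preimage of a closed set. As $\Per_H$ is a $T_0$-space, the map is then injective and closed.
\end{proof}

\subsection{Realizing supports}

\begin{proposition}\label{prop:realization}
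Suppose that $2p\ge n+\dim H$ and that $\fp$ has finite $H$-orbit. Then $\bigcup_{g\in H}V(g\fp)$ is the support of an object of $\cC_H$.
\end{proposition}

\begin{proof}
For $\fp=I_n$, use a finite spectrum of type $n$. Otherwise $Q=E_0/\fp$ has positive depth, and so has projective dimension at most $n-1$.

Choose an open torsion-free pro-$p$ subgroup $U\subseteq H\cap\bS_n$ stabilizing $\fp$. It has cohomological dimension $\dim H$. The base change of $E^{hU}$ along $E^{hH}\to E$ is $\prod_{H/U}E$. So restriction of scalars maps $\cC_U$ to $\cC_H$ and replaces a support by the union of its $H$-translates. We may thus assume that $H=U$.

The central subgroup $\mu_{p-1}\subset\Z_p^\times$ acts on $A^\bullet$. Put $P^\bullet=\tau_{\ge0}\bigl((A^\bullet)^{h\mu_{p-1}}\bigr)$. Then $\pi_jP^s=C(U^s,E_j)$ if $j\ge0$ is divisible by $2p-2$, and $\pi_jP^s=0$ otherwise. The ring $C(U^s,E_0)$ is flat over $E_0$, being the completion of a free module. Hence $Q^\bullet=C(U^\bullet,Q)$ is a cartesian cosimplicial module over $\pi_0P^\bullet$ that is perfect in each degree.

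We lift $Q^\bullet$ along the Postnikov tower of $P^\bullet$, which consists of square-zero extensions \cite[Section 7.4.1]{HA}. By the deformation theory of connective modules \cite[Section 16.2]{SAG}, the obstruction to passing from $\tau_{\le j-1}P^\bullet$ to $\tau_{\le j}P^\bullet$ lies in
\[
\pi_{-j-2}\Tot\mathrm{RHom}_{\pi_0P^\bullet}\bigl(Q^\bullet,Q^\bullet\otimes_{\pi_0P^\bullet}\pi_jP^\bullet\bigr).
\]
This group vanishes if $0<j<2p-2$. In general it is built from subquotients of the groups
\[
H^s_{\mathrm{cts}}\bigl(U,\Ext^i_{E_0}(Q,Q\otimes_{E_0}E_j)\bigr),\qquad s+i=j+2.
\]
These vanish for $j\ge2p-2$, because then $s+i\ge2p>\dim H+n-1$.

In the limit we obtain a connective $P^\bullet$-module whose base change to $\pi_0P^\bullet$ is $Q^\bullet$. It is cartesian and degreewise perfect, since both properties of connective modules can be checked after this base change \cite[Section 2.7.3]{SAG}. Its homotopy in cosimplicial degree zero is $Q\otimes_{E_0}\pi_*P^0$, as the Postnikov spectral sequence is concentrated in even degrees. Extend scalars along $P^\bullet\to A^\bullet$ and apply \eqref{eq:descent}. The result is an object of $\cC_U$ whose base change to $E$ has homotopy $E_*/\fp$.
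\end{proof}

\section{Monodromy along a formal curve}\label{sec:monodromy}

We return to a general perfect field $k\supseteq\F_{p^n}$. Fix a prime $\fq\ne I_n$ containing $p$. Put $h=h(\fq)$ and $B=B(\fq)$, so that $0<h<n$, and let $\Delta$ be the centralizer of $B$ in $D$.

Choose a discrete valuation ring of $\Frac(R/\fq)$ dominating $R/\fq$, complete it, and enlarge its residue field. This gives an algebraically closed field $\kappa\supseteq k$ and a local homomorphism
\[
x\colon R\to\kappa[[t]]\quad\text{with kernel }\fq.
\]
Fix a continuous $W(k)$-algebra lift $\tilde x\colon R\to W(\kappa)[[t]]$ with $\tilde x(u_i)\in(t)$. Let $\Omega$ be an algebraic closure of $\kappa((t))$, and put $\Gamma=\Aut(\Omega/\kappa((t)))$. We embed $W(\kappa)[[t]]$ in $W(\Omega)$ by $t\mapsto[t]$.

We have $X_\Omega=X^0\times X^{\et}$, where $X^0$ is a one-dimensional formal group of height $h$ and $T=T_pX^{\et}$ has rank $n-h$. Define $p$-divisible formal groups over $\Omega$ by
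\[
G=\Hom_{\Z_p}(T,X^0),\qquad G^B=\Hom_{\cO(\fq)}(T,X^0)_{\mathrm{red}}.
\]
The group $\Gamma$ acts semilinearly on both, and $\dim G^B=(n-h)/\dim_{\Q_p}B$. The aim of this section is the following result.

\begin{theorem}\label{thm:irreducible}
The only $\Gamma$-stable $p$-divisible subgroups of $G^B$ are $0$ and $G^B$.
\end{theorem}

\subsection{The monodromy group}

Put $K_0=W(\kappa)[1/p]$ and $\cE^+=W(\kappa)[[t]][1/p]$. Let $\cR^+$ be the ring of analytic functions on the open unit disc over $K_0$. Let $\cR$ be the Robba ring, $\cE^\dagger\subset\cR$ its subfield of bounded elements, and $\cE$ the $p$-adic completion of $\cE^\dagger$. All of these carry the Frobenius $\varphi$ with $\varphi(t)=t^p$. We use the following standard facts \cite[Chapters 15--18]{Kedlaya}: the ring of integers $\cO_{\cE^\dagger}$ is henselian, the units of $\cR$ lie in $\cE^\dagger$, we have $\cR^+\cap\cE^\dagger=\cE^+$, and every $(\varphi,\nabla)$-module over $\cE^+$ acquires a basis of horizontal sections over $\cR^+$.

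Let $\cN_x=\tilde x^*\cN[1/p]$ and $\cA=\End(\cN_x)$. Consider the Tannakian category generated by $\cA$ among $(\varphi,\nabla)$-modules over $\cE^+$. Since $X_0$ is isoclinic, every object $\cP$ has a unit-root fiber at $t=0$. Hence
\[
\cP\longmapsto P=(\cP/t)^{\varphi=1}
\]
is a fiber functor over $\Q_p$, and $P\otimes K_0$ is the space of horizontal sections of $\cP\otimes\cR^+$. Let $M$ be the Tannaka group. The fiber of $\cA$ is $D$, so $M$ is a group of automorphisms of this algebra, and $\Lie M\subseteq[D,D]$.

The horizontal sections of $\cP$ itself form a $\varphi$-stable subspace of $P\otimes K_0$, which is therefore $P^M\otimes K_0$. The Dieudonn\'e functor over $\kappa[[t]]$ is fully faithful \cite{dJ95}, and $x$ has kernel $\fq$. Consequently $D^M=B$.

By the \emph{slopes} of $\cP$ we mean those of $\cP\otimes\cE$. Their sum is zero, because an object of rank one has the same slope as its fiber. The slopes of $\cA$ are $0$ and $\pm1/h$.

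\begin{lemma}\label{lem:tannaka}
Let $\cP$ be an object as above.
\begin{enumerate}
\item If $\cP$ has no positive slope, then $M$ acts trivially on $P$.
\item The group $M$ is connected.
\item If $\cQ\subseteq\cP\otimes\cE^\dagger$ is a $\nabla$-submodule, then $\cQ\otimes\cR=Q\otimes\cR$ for an $M$-stable subspace $Q\subseteq P\otimes K_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) All slopes are zero. Lift $v\in P$ to $\tilde v\in\cP$. The horizontal section through $v$ is the $t$-adic limit of the $\varphi^j(\tilde v)$. This sequence is $p$-adically bounded because $\cP\otimes\cE$ is unit-root. So the limit lies in $\cP$, and $v\in P^M$.

(2) Suppose that $M$ acts on $P$ through a finite group. Then the tensor powers of $\cP$ involve only finitely many irreducible objects, and hence finitely many slopes. So all slopes of $\cP$ vanish, and (1) applies.

(3) A direct summand of a trivial $\nabla$-module over $\cR$ that is stable under $\nabla$ is spanned by horizontal sections. This defines $Q$. Generators of the lines $\bigwedge^aQ$ and $\bigwedge^a\cQ$, where $a=\dim Q$, differ by a unit of $\cR$. Hence a generator of $\bigwedge^aQ$ has coordinates in $\cR^+\cap\cE^\dagger=\cE^+$, with respect to a basis of $\bigwedge^a\cP$. It is therefore fixed by $M$, so $Q$ is $M$-stable.
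\end{proof}

\begin{proposition}\label{prop:monodromy}
The Lie algebra $[\Delta,\Delta]$ is a nonabelian simple ideal of $\Lie M$, and it generates $\Delta$ as an associative algebra.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:tannaka}(2), $B$ is the centralizer of $\Lie M$. If $\Lie M$ were abelian, then $B$ would contain a field of degree $n$, contrary to \eqref{eq:constraint}. So by Lemma \ref{lem:lie}, $\Lie M$ has a nonabelian simple ideal of the form $[\Delta_1,\Delta_1]$, which generates the division algebra $\Delta_1$.

Let $F$ be the center of $\Delta_1$, and let $B_1\supseteq B$ be its centralizer. Both $\Delta_1$ and $B_1$ are $M$-stable, and $M$ fixes $F$. Multiplication $\Delta_1\otimes_FB_1\to D$ is injective. The corresponding subobjects $\mathcal D_1$ and $\mathcal B_1$ of $\cA$ thus admit an embedding
\[
\mathcal D_1\otimes_{F\otimes\cE^+}\mathcal B_1\hookrightarrow\cA.
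\]
An isocrystal over $\Omega$ with an action of $F$ is free over $F\otimes W(\Omega)[1/p]$. Applying this to the isoclinic summands, we see that the largest slope of the left side is the sum of the largest slopes of its two factors.

By Lemma \ref{lem:tannaka}(1), the largest slope of $\mathcal D_1$ is positive, so it is $1/h$. This is the largest slope of $\cA$, so $\mathcal B_1$ has no positive slope. The same lemma gives $B_1\subseteq D^M=B$. Hence $B_1=B$ and $\Delta_1=\Delta$.
\end{proof}

Let $\cL\subset\cA$ be the subobject with fiber $[\Delta,\Delta]$. The commutant of $B$ in $\cA$ is the sum of $\cL$ and a trivial object, whose fiber is the center of $\Delta$.

\subsection{The quotient of largest slope}

We need two results of de Jong \cite[Sections 5 and 8]{dJ98}, in the form given in \cite[Section 2]{Tsuzuki}. There is a Frobenius-equivariant extension $\cE\subset\widetilde\cE$, where $\widetilde\cE$ is the field of fractions of the Witt vectors of an algebraically closed field, and a Frobenius-stable subfield $\widetilde\cE^\dagger\subset\widetilde\cE$ containing $\cE^\dagger$, with the following properties.
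\begin{enumerate}
\item[(a)] The map $\cE\otimes_{\cE^\dagger}\widetilde\cE^\dagger\to\widetilde\cE$ is injective.
\item[(b)] Let $\cP^\dagger$ be a $\varphi$-module over $\cE^\dagger$ whose largest slope is $1/h$, with multiplicity $\mu$. Then the solutions of $\varphi^hv=pv$ in $\cP^\dagger\otimes\widetilde\cE^\dagger$ form a $\Q_{p^h}$-vector space of dimension $\mu$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:irreducible}]
Put $\cL^\dagger=\cL\otimes\cE^\dagger$. By Lemma \ref{lem:tannaka}(3), a $(\varphi,\nabla)$-submodule of $\cL^\dagger$ corresponds to a subspace of $[\Delta,\Delta]\otimes K_0$ that is stable under $M$ and $\varphi$. Such a subspace is defined over $\Q_p$. So $\cL^\dagger$ is irreducible, by Proposition \ref{prop:monodromy}.

Let $\cL_1$ be the quotient of slope $1/h$ in the slope filtration of $\cL\otimes\cE$. The part of slope $1/h$ in $\cA\otimes W(\Omega)[1/p]$ is $\Hom(\mathbb D(X^{\et}),\mathbb D(X^0))[1/p]$, which is the isocrystal of $G$. Passing to the commutant of $B$, we find that $\cL_1\otimes W(\Omega)[1/p]$ is the isocrystal of $G^B$, compatibly with $\Gamma$.

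A nonzero $\Gamma$-stable $p$-divisible subgroup $Y\subseteq G^B$ gives a nonzero $\Gamma$-equivariant quotient of this isocrystal. The operator $p^{-1}\varphi^h$ on $\cL_1$ is unit-root, so the equivalence between unit-root modules and Galois representations descends this quotient to a quotient $\cQ$ of the $\varphi$-module $\cL_1$. It is a quotient of $\nabla$-modules as well. Indeed, the second fundamental form of its kernel is a Frobenius-equivariant map from a module of slope $1/h$ to the module $\cQ\,dt$ of slope $1+1/h$, so it vanishes.

The kernel of $\cL^\dagger\to\cQ$ is a proper $(\varphi,\nabla)$-submodule, hence zero. By (a), the composite
\[
\cL^\dagger\otimes_{\cE^\dagger}\widetilde\cE^\dagger\longrightarrow\cQ\otimes_{\cE^\dagger}\widetilde\cE^\dagger\longrightarrow\cQ\otimes_\cE\widetilde\cE
\]
is injective. Comparing the solutions of $\varphi^hv=pv$ on both sides and using (b), we get $\operatorname{rank}\cL_1\le\operatorname{rank}\cQ$. Hence $Y=G^B$.
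\end{proof}

\section{Invariant primes in characteristic \texorpdfstring{$p$}{p}}\label{sec:charp}

We keep the notation of Section \ref{sec:monodromy}. We will prove the following.

\begin{theorem}\label{thm:charp}
If $\fs(\fq)\ne B(\fq)$, then $\fq$ is special and $\dim R/\fq=(n-h)/\dim_{\Q_p}B$.
\end{theorem}

\subsection{Serre--Tate coordinates}\label{ssec:st}

Put $\widehat R=W(\Omega)[[y_1,\dots,y_{n-1}]]$, and define the Taylor expansion map
\[
\tau\colon R\to\widehat R,\qquad\tau(f)=\sum_I\tilde x(\partial^{[I]}f)\,y^I.
\]
It extends to a local homomorphism $R_\fq\to\widehat R$. Since $k$ is perfect, the Jacobian criterion \cite[Theorem 30.10]{Matsumura} shows that a regular system of parameters of $R_\fq$ maps to part of one of $\widehat R$. Hence $R_\fq\to\widehat R$ is faithfully flat, and
\[
\widehat Z=\Spf(\widehat R/\fq\widehat R)
\]
is formally smooth over $\Omega$ of dimension $d=\dim R/\fq$. The Kodaira--Spencer map of $\tau^*X$ is an isomorphism, so $\tau^*X$ is the universal deformation of $X_\Omega$ \cite[4.8]{Illusie}.

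A deformation $\cX$ of $X_\Omega$ is the same as a deformation $\cX^0$ of $X^0$ together with a homomorphism $q\colon T\to\cX^0$; see \cite[Appendix]{Messing} and \cite[Section 2]{Katz}. The parameter is recovered as follows. Suppose that $\cX$ is identified with $X^0\times X^{\et}$ modulo an ideal of definition. For $\lambda=(\lambda_j)\in T$, choose points $\tilde\lambda_j$ of $\cX$ lifting $(0,\lambda_j)$. Then
\begin{equation}\label{eq:q}
q(\lambda)=\lim_jp^j\tilde\lambda_j.
\end{equation}

The ideal $I_h\widehat R$ is generated by $p$ and the coefficients of the $p$-series in degrees less than $p^h$. It therefore cuts out the locus where $p=0$ and $\cX^0$ is the trivial deformation. Thus $\Spf(\widehat R/I_h\widehat R)=G$, and $\widehat Z\subseteq G$.

The group $\Gamma$ acts on the coefficients of $\widehat R$ and fixes $\tau(R)$. By functoriality of $q$, this induces the natural action on $G$. In particular, $\widehat Z$ is $\Gamma$-stable. So is the closed formal subgroup $\Sigma\subseteq G$ of translations that preserve $\widehat Z$.

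\subsection{Producing a translation}

\begin{proposition}\label{prop:translation}
If $\fs(\fq)\ne B(\fq)$, then $\Sigma$ has positive dimension.
\end{proposition}

\begin{proof}
Let $v$ be the $t$-adic valuation of $\Omega$. By a \emph{point} we mean a tuple in $\Omega^{n-1}$ of positive valuation, viewed as a homomorphism $R\to\Omega$. For points $z,z'$ and any $f\in R$ we have
\begin{equation}\label{eq:lipschitz}
v(f(z)-f(z'))\ge v(z-z').
\end{equation}
By hypothesis, the stabilizer of $\fq$ contains elements $g_m\to1$ that act nontrivially on $R/\fq$. Since $x$ has kernel $\fq$, the numbers $e_m=v(g_mx-x)$ are finite. They tend to infinity.

\emph{Step 1: rescaling the valuation.} Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. For a sequence $a=(a_m)$ in $\Omega$, put $w(a)=\lim_{\mathcal U}v(a_m)/e_m\in[-\infty,\infty]$. The quotient
\[
V=\{w\ge0\}/\{w=\infty\}
\]
is a valuation ring with real valuation $w$, and it is complete by the usual diagonal argument. The constant sequences form a subfield $\Omega\subset V$. For $\epsilon>0$, write $\fa_\epsilon=\{w\ge\epsilon\}\subset V$.

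A sequence of points $z=(z_m)$ with $w(z-x)>0$ defines a homomorphism $R\to V$. By Taylor's formula, this is the composite of $\tau$ with the continuous map $\widehat R\to V$ given by $y\mapsto z-x$. Every $V$-valued point of $\Spf\widehat R$ arises in this way, and the constant sequence $x$ gives the origin.

Put $\mathbf gz=(g_mz_m)$. By \eqref{eq:lipschitz}, this defines a self-map of the set of $V$-valued points, and $w(\mathbf gx-x)=1$. It preserves $\widehat Z(V)$, because for $f\in\fq$ each $g_m^*f$ is an $R$-linear combination of fixed generators of $\fq$.

\emph{Step 2: the limiting automorphism.} On each $X[p^j]$, the isomorphisms $\phi_{g_m}$ are given by matrices over $R$. Evaluating them at the $z_m$ gives an isomorphism $\phi_z\colon X_z\to X_{\mathbf gz}$ over $V$. Modulo $\fa_1$, the map $\phi_x$ is an automorphism $\alpha$ of the constant group $X^0\times X^{\et}$. If $0<\epsilon\le\min(1,w(z-x))$, then $\phi_z\equiv\alpha$ modulo $\fa_\epsilon$, by \eqref{eq:lipschitz}.

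Over any local $\Omega$-algebra, the endomorphisms of $X^0$ and of $X^{\et}$ are defined over $\Omega$. For $X^0$ this follows by choosing a Honda coordinate, in which the coefficients of an endomorphism satisfy $a^{p^h}=a$. Also, there are no nonzero maps $X^0\to X^{\et}$. So $\alpha=\alpha_0+\nu$, where $\alpha_0\in\Aut(X_\Omega)$ and $\nu\colon X^{\et}\to X^0$ is defined over $V/\fa_1$. The map $\nu$ vanishes over the residue field of $V$.

It follows that, on each $X[p^j]$, the matrices of $\phi_{g_m}$ at $x$ converge $v$-adically along $\mathcal U$ to that of $\alpha_0$. They also converge to the identity, because $g_m\to1$. Hence $\alpha=1+\nu$.

\emph{Step 3: the translation.} Let $z\in\widehat Z(V)$, and choose $\epsilon$ as above. The connected parts of $X_z$ and $X_{\mathbf gz}$ are both the trivial deformation of $X^0$. By rigidity, $\phi_z$ induces the identity on them. If $\tilde\lambda_j$ lifts $(0,\lambda_j)$ from $V/\fa_\epsilon$, then $\phi_z(\tilde\lambda_j)$ lifts $(\nu(\lambda_j),\lambda_j)$. So \eqref{eq:q} gives
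\[
q_{\mathbf gz}=q_z+\eta,\qquad\text{where}\quad\eta(\lambda)=-\lim_jp^j\,\widetilde{\nu(\lambda_j)}
\]
and $\widetilde{\nu(\lambda_j)}\in X^0(V)$ is any lift of $\nu(\lambda_j)$. The element $\eta\in G(V)$ does not depend on $z$ or $\epsilon$. Taking $z=x$ shows that $\eta\ne0$. We have shown that $\widehat Z(V)+\eta\subseteq\widehat Z(V)$.

Write $\widehat Z=\Spf\Omega[[s_1,\dots,s_d]]$. For $f$ in the ideal of $\widehat Z$, expand $f(y+_Gs)=\sum_If_I(y)s^I$, where $y$ is the variable on $G$. The series $f_I$ generate the ideal of $\Sigma$. The power series $\sum_If_I(\eta)s^I\in V[[s]]$ vanishes on $\fm_V^d$, so it is zero. Hence $\eta$ is a nonzero point of $\Sigma$ with values in a domain, and $\Sigma$ is not finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:charp}]
As $\Omega$ is perfect, $Y=\Sigma_{\mathrm{red}}$ is a smooth formal subgroup of $G$. Multiplication by $p$ is finite on it, so it is $p$-divisible. It is $\Gamma$-stable and contained in $\widehat Z$, and it is nonzero by Proposition \ref{prop:translation}.

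Put $\fa=I_h+J(\cO(\fq))\subseteq\fq$. An endomorphism of $X_\Omega$ that lifts to a deformation must commute with its parameter $q$. Hence
\[
Y\subseteq\widehat Z\subseteq\Spf(\widehat R/\fa\widehat R)_{\mathrm{red}}\subseteq G^B.
\]
By Theorem \ref{thm:irreducible}, all of these inclusions are equalities. This gives the dimension formula. By flatness, we also get
\[
\dim R_\fq/\fa R_\fq=\dim\widehat R/\fa\widehat R-\dim\widehat R/\fq\widehat R=0.
\]
So $\fq$ is a minimal prime of $\fa$.
\end{proof}

\section{Invariant primes in characteristic zero}\label{sec:char0}

\begin{theorem}\label{thm:char0}
Let $\fp\subset R$ be a prime with $p\notin\fp$ and $\fs(\fp)\ne B(\fp)$. Then $\fp$ is special and $\dim R/\fp=n/\dim_{\Q_p}B(\fp)$.
\end{theorem}

Put $\fs=\fs(\fp)$. Let $\fq$ be a minimal prime of $\fp+(p)$, and put $d=\dim R/\fq=\dim R/\fp-1$. If $d$ were zero, then $R/\fp$ would be finite over $W(k)$ and would have only finitely many automorphisms. Hence $d\ge1$, and we may use the notation of Sections \ref{sec:monodromy} and \ref{ssec:st} for $\fq$. In particular, $B=B(\fq)\supseteq B(\fp)$. The stabilizer of $\fp$ permutes the minimal primes of $\fp+(p)$, so $\fs\subseteq\fs(\fq)$.

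\subsection{The action on the special fiber}

We first exclude the possibility that the stabilizer moves $V(\fp)$ but fixes its special fiber.

\begin{proposition}\label{prop:fiber}
We have $\fs\cap B\subseteq B(\fp)$.
\end{proposition}

\begin{proof}
Let $\xi\in\fs\cap B$ and $L=\Q_p(\xi)$. For large $c$, the element $\gamma=\exp(p^c\xi)$ stabilizes $\fp$ and lies in $\cO(\fq)^\times$. We must show that a power of $\gamma$ acts trivially on $R/\fp$.

The substitution $y_i\mapsto\tau(\gamma u_i)-\tilde x(u_i)$ has constant terms divisible by $p$. It defines an automorphism of $\widehat R$ that extends the action of $\gamma$ on $R$. Pulling back $\phi_\gamma$ shows that it is the automorphism of the deformation space induced by $\gamma\in\Aut(X_\Omega)$.

Let $C$ be a completed algebraic closure of $W(\Omega)[1/p]$. Let $\mathcal Z$ be the rigid generic fiber over $C$ of $\Spf(\widehat R/\fp\widehat R)$. It is a $\gamma$-stable closed subspace of an open polydisc, and it is nonempty by faithful flatness. Fix a point $z_0\in\mathcal Z$. The kernel of the resulting map $R\to\cO_C$ lies between $\fp$ and $\fq$ and does not contain $p$, so it equals $\fp$. It thus suffices to show that a power of $\gamma$ fixes $z_0$.

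Put $N=\mathbb D(X_\Omega)\otimes C=N^0\oplus N^{\et}$, where $N^{\et}=\Hom(T,C)$. For a point $z=(\cX^0,q)$ of $\mathcal Z$, rigidity identifies $N$ with the rational Dieudonn\'e module of $X_z$. The integral Dieudonn\'e module then defines a norm $\|\cdot\|_z$ on $N$. A generator of $\omega$ gives a vector $e(z)\in N$ with $\|e(z)\|_z=1$, which depends analytically on $z$. Its component in $N^{\et}$ is $\pm\log\circ\,q$, where $\log$ is the logarithm of $\cX^0$ normalized by this generator; see \cite[Section 3.2 and Lemma 3.5.1]{SW}.

Some power of $\fq R_\fq$ is contained in $(\fp,p)R_\fq$. So there is a $\rho<1$ such that all elements of $\fq$, and in particular those of $I_h$, have absolute value at most $\rho$ on $\mathcal Z$. Drinfeld's lemma now gives two estimates, both uniform in $z\in\mathcal Z$.
\begin{enumerate}
\item[(i)] Each element of $L$ has bounded operator norm for $\|\cdot\|_z$.
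\item[(ii)] The quotient norms induced by $\|\cdot\|_z$ on $N/N^{\et}$ lie between two constant multiples of a fixed norm.
\end{enumerate}
The restriction of $\|\cdot\|_z$ to $N^{\et}$ does not depend on $z$. Together with (ii), this shows that $\inf_z\|v\|_z>0$ for each nonzero $v\in N$.

Decompose $e(z_0)=\sum_\sigma v_\sigma$ into nonzero eigenvectors for distinct embeddings $\sigma\colon L\to C$. Let $\mathcal Y\subseteq\mathcal Z$ be the reduced closed analytic subspace on which $e(z)$ lies in the span of the $v_\sigma$. It is $\gamma$-stable and contains $z_0$. On $\mathcal Y$, write $e(z)=\sum_\sigma c_\sigma(z)v_\sigma$. By (i), applied to the idempotents of $L\otimes C$, the quantities $|c_\sigma(z)|\,\|v_\sigma\|_z$ are bounded. Hence the $c_\sigma$ are bounded, and so $\log\circ\,q$ is bounded on $\mathcal Y$.

Let $\mathcal Y_0$ be the connected component of $z_0$, and let $\lambda$ run through a basis of $T$. Choose $a$ with $|p^a\log q(\lambda)|<|p|^2$ on $\mathcal Y$. Then
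\[
[p^a]q(\lambda)-_{\cX^0}\exp\bigl(p^a\log q(\lambda)\bigr)
\]
is a section of the kernel of the logarithm. This kernel is the disjoint union, over $j\ge0$, of the finite \'etale covers of points of exact order $p^j$. So on $\mathcal Y_0$ the section is killed by a fixed $p^j$, and therefore $|[p^{a+j}]q(\lambda)|<|p|^2$.

Up to a unit, the series $[p^{a+j}]$ is a monic polynomial whose lower coefficients have absolute value at most $\rho$. It follows that $|q(\lambda)|\le\rho'$ on $\mathcal Y_0$, for some $\rho'<1$. The $q(\lambda)$ and the coordinates of $\cX^0$ form a system of coordinates on our open polydisc. Thus $\mathcal Y_0$ is a closed analytic subspace of the open polydisc that is contained in a smaller closed polydisc. Such a space is both affinoid and proper, hence finite. So $z_0$ is isolated in $\mathcal Y$. Since $\gamma^{p^m}z_0\to z_0$, a power of $\gamma$ fixes $z_0$.
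\end{proof}

Since $\fs\not\subseteq B(\fp)$, we conclude that $\fs\not\subseteq B$. Theorem \ref{thm:charp} therefore applies to $\fq$ and gives
\begin{equation}\label{eq:dim}
d=(n-h)/\dim_{\Q_p}B.
\end{equation}

\subsection{Tangent vectors and monodromy}

The curve $\tilde x$ need not lie on $V(\fp)$. Near its boundary, however, it stays close to a curve that does.

\begin{lemma}\label{lem:nearby}
There are a finite field extension $\cE'/\cE^\dagger$ and a continuous homomorphism $z\colon\cO(\fX)\to\cR'=\cR\otimes_{\cE^\dagger}\cE'$ with the following properties.
\begin{enumerate}
\item We have $z(R)\subseteq\cE'$, and $R\cap\ker z=\fp$.
\item There is an isomorphism $\cN_x\otimes\cE'\cong z^*\cN$ over $\cE'$ which, over $\cR'$, carries $\tilde x^*s$ to $z^*s$ for all $s\in N_0$.
\item There is a point $z_1$ of $\fX$, with values in a complete valued field, at which $\ker z$ vanishes and whose kernel on $R$ is $\fp$.
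\end{enumerate}
\end{lemma}

\begin{proof}
Choose a map $A_0=W(k)[[t_1,\dots,t_d]]\to R$ such that $A=R/\fp$ is a finite extension of $A_0$. The kernel of $x$ on $A_0$ is $(p)$. So $\tilde x$ is injective on $A_0$ and extends to a map $(A_0)_{(p)}\to\cO_{\cE^\dagger}$. Hence $A\otimes_{A_0}\cO_{\cE^\dagger}$ is finite free over $\cO_{\cE^\dagger}$.

The map $x$ defines a homomorphism from this algebra to $\kappa((t))$. Let $\cO'$ be the quotient of the algebra by a minimal prime contained in the kernel. It is a domain that is finite free over $\cO_{\cE^\dagger}$, and it is local because $\cO_{\cE^\dagger}$ is henselian. Put $\cE'=\cO'[1/p]$, and let $z\colon R\to A\to\cO'$ be the evident map. It is injective on $A_0$, so its kernel is $\fp$.

The elements $b_i=z(u_i)-\tilde x(u_i)$ lie in the maximal ideal of $\cO'$. Both $z$ and $\tilde x$ factor through continuous maps to the finite $W(\kappa)[[t]]$-algebra $A\otimes_{A_0}W(\kappa)[[t]]$. Taylor's formula therefore gives, $p$-adically in $\cO'$,
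\begin{equation}\label{eq:taylor}
z(f)=\sum_I\tilde x(\partial^{[I]}f)\,b^I\qquad(f\in R).
\end{equation}

Fix a basis of $\cO'$ over $\cO_{\cE^\dagger}$. Some power of each $b_i$ lies in $p^2\cO'$. So on a sufficiently thin annulus $\rho_0\le|t|<1$, the structure constants of $\cO'$ and the coordinates of the $b_i$ are bounded analytic functions, and multiplication by that power has supremum norm at most $|p|$. It follows that $\|b^I\|\le c\,\theta^{|I|}$ on this annulus, for constants $c$ and $\theta<1$.

For $f\in\cO(\fX)$, we have the Cauchy estimates $|\partial^{[I]}f|_r\le|f|_r\,r^{-|I|}$ on the polydisc of radius $r<1$. They show that \eqref{eq:taylor} converges on every closed subannulus. This extends $z$ continuously to $\cO(\fX)$ and proves (1).

In the notation of \eqref{eq:convergent}, we have $z(\Pi)=\Theta\,\tilde x(\Pi)$, where $\Theta=\sum_I\tilde x(C_I)b^I$. By \eqref{eq:convergent}, this series converges in the supremum norm. So $\Theta$ is bounded, that is, it has entries in $\cE'$. It is invertible because $\Pi$ is. This proves (2).

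For (3), note that $z$ takes values in a finite free algebra over the ring of analytic functions on the annulus. Take a point of this algebra above the Gauss point of radius $\rho_0$. The resulting map $R\to\mathcal H$ to its completed residue field kills $\fp$ and is injective on $A_0$, so its kernel is $\fp$.
\end{proof}

Use Lemma \ref{lem:nearby}(2) to identify $z^*\End(\cN)$ with $\cA\otimes\cE'$. Let $\cF\subseteq\cA\otimes\cE'$ be the subspace of elements whose image under \eqref{eq:ks} is a derivation $R\to\cE'$ that kills $\fp$. Such a derivation is determined by its values on $t_1,\dots,t_d$. Hence the image of $\cF$ in $z^*\Hom(\omega,\cN/\omega)$ has dimension at most $d$.

\begin{proposition}\label{prop:tangent}
We have $\cL\otimes\cE'\subseteq\cF$.
\end{proposition}

\begin{proof}
Put $\cF_0=\cF\cap(\cA\otimes\cE^\dagger)$. Inductively, let $\cF_{j+1}$ be the kernel of the $\cE^\dagger$-linear map $\cF_j\to(\cA\otimes\cE^\dagger)/\cF_j$ induced by $\nabla_{d/dt}$. This chain stabilizes at a $\nabla$-submodule $\cF_\infty$. By Lemma \ref{lem:tannaka}(3), it corresponds to an $M$-stable subspace $S\subseteq D\otimes K_0$.

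Let $\xi\in\fs$. For $f\in\fp$, the continuity of $z$ gives $z(\delta_\xi f)=0$. So the horizontal section $\xi\in\cA\otimes\cR$ lies in $\cF\otimes_{\cE^\dagger}\cR$. Since $\cR$ is flat over the field $\cE^\dagger$, it lies in $\cF_0\otimes\cR$. Being horizontal, it then lies in every $\cF_j\otimes\cR$. Hence $\fs\subseteq S$.

Put $\fg=[\Delta,\Delta]$. By Proposition \ref{prop:monodromy}, $S$ is stable under $\fg$, so $[\fg,\fs]\subseteq S$. As $\fs$ normalizes $B$, it normalizes $\fg$, so $[\fg,\fs]\subseteq\fg$. Finally $[\fg,\fs]\ne0$, because $\fs$ is not contained in the centralizer $B$ of $\fg$. So $S\cap\fg$ is a nonzero ideal of the simple Lie algebra $\fg$. It follows that $\fg\subseteq S$, and hence $\cL\subseteq\cF_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char0}]
Let $F$ be the common center of $B$ and $\Delta$, and put $l=[F:\Q_p]$. Let $m$ and $r$ be the degrees of $B$ and $\Delta$ over $F$. Then $n=lmr$, and $r\ge2$ by Proposition \ref{prop:monodromy}. By \eqref{eq:dim},
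\[
d=\frac{n-h}{lm^2}<\frac rm.
\]
Over an algebraic closure of $\cE'$, the action of $B$ gives a decomposition $z^*\cN=\bigoplus_\sigma U_\sigma\otimes V_\sigma$. Here $\sigma$ runs over the embeddings of $F$, $\dim U_\sigma=m$ and $\dim V_\sigma=r$. In this decomposition, $\cL$ becomes $\prod_\sigma\mathfrak{sl}(V_\sigma)$.

Let $e=\sum_\sigma e_\sigma$ generate $z^*\omega$, and let $a\ge1$ be the number of its nonzero components. If $e_\sigma\ne0$, then $\mathfrak{sl}(V_\sigma)e_\sigma$ has dimension at least $r$. On the other hand, Proposition \ref{prop:tangent} shows that $\cL e$ has dimension at most $d+1$. Therefore
\[
ar\le d+1<\frac rm+1.
\]
Since $r\ge2$, this forces $m=1$, $a=1$ and $d=r-1$.

Thus $B=F$ preserves the line $z^*\omega$. By \eqref{eq:ks}, the derivations $\delta_\xi$ for $\xi\in F$ vanish at the point $z_1$ of Lemma \ref{lem:nearby}(3). So $F^\times$ fixes $\pi(z_1)$. The fibers of $\pi$ are discrete, so an open subgroup of $\cO_F^\times$ fixes $z_1$, and hence acts trivially on $R/\fp$. This shows that $B(\fp)=F$, and $\dim R/\fp=d+1=n/l$.

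Finally, the \'etale map $\pi$ sends the generic fiber of $V(J(\cO(\fp)))$ into the variety of $F$-stable lines. That variety has dimension $r-1=d$. So no prime strictly contained in $\fp$ contains $J(\cO(\fp))$, and $\fp$ is special.
\end{proof}

\section{Consequences for closed subgroups}\label{sec:consequences}

Let $k=\F_{p^n}$, and let $H\subseteq\bG_n$ be a closed subgroup with Lie algebra $\fh$. The minimal primes of an $H$-invariant radical ideal have finite orbits, so the next result classifies all such ideals.

\begin{corollary}\label{cor:periodic}
A prime $\fp\subset E_0$ has finite $H$-orbit if and only if either $\fh\subseteq B(\fp)$, or $\fp$ is special and $\fh$ normalizes $B(\fp)$.
\end{corollary}

\begin{proof}
The orbit is finite if and only if $\fh\subseteq\fs(\fp)$. In that case $\fh$ normalizes $B(\fp)$. If moreover $\fh\not\subseteq B(\fp)$, then $\fp\ne I_n$, and $\fp$ is special by Theorem \ref{thm:charp} or Theorem \ref{thm:char0}.

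Conversely, we have $B(\fp)\subseteq\fs(\fp)$, which settles the first case. In the second case, an open subgroup of $H$ normalizes the order $\cO(\fp)$. It therefore permutes the finitely many minimal primes of $I_{h(\fp)}+J(\cO(\fp))$.
\end{proof}

\begin{lemma}\label{lem:small}
Suppose that $\fh\not\supseteq[D,D]$. Then $\dim H\le n^2/2$. Moreover, $\fh$ normalizes a subalgebra $B\ne\Q_p$ of $D$ that is either a field, or is central over $\Q_p$ of dimension less than $n$.
\end{lemma}

\begin{proof}
If $\fh$ centralizes a field $B\ne\Q_p$, then $\dim\fh\le n^2/[B:\Q_p]$, and we are done. Otherwise $\fh$ is not abelian, so by Lemma \ref{lem:lie} it has a simple ideal $[\Delta,\Delta]$. The center of $\Delta$ commutes with $\fh$, so it is $\Q_p$. Also $\Delta\ne D$, by hypothesis.

Thus $D=\Delta\otimes\Delta'$, where $\Delta'$ is the centralizer of $\Delta$, and $\fh\subseteq\Delta+\Delta'$ normalizes both factors. Since $D$ is a division algebra over a local field, the degrees of the factors are coprime. Call them $a<b$, so that $a\ge2$ and $ab=n$. Then $\dim\fh\le a^2+b^2\le n^2/2$, and we take $B$ to be the factor of dimension $a^2<n$.
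\end{proof}

\begin{corollary}\label{cor:optimal}
The ideals $I_0,\dots,I_n$ are the only primes with finite $H$-orbit if and only if $\fh\supseteq[D,D]$.
\end{corollary}

\begin{proof}
The case $n=1$ is trivial, so let $n\ge2$. Suppose that $\fh\supseteq[D,D]$ and that $\fp\ne I_n$ has finite orbit. The only subalgebras of $D$ normalized by $[D,D]$ are $\Q_p$ and $D$, and \eqref{eq:constraint} excludes $B(\fp)=D$. So $B(\fp)=\Q_p$. By Corollary \ref{cor:periodic}, $\fp$ is special, which here means that $\fp=I_{h(\fp)}$. In particular, $B(I_h)=\Q_p$ for $h<n$.

Now suppose that $\fh\not\supseteq[D,D]$, and take $B$ as in Lemma \ref{lem:small}. It suffices to find a prime $\fp'\ne I_n$ with $B\subseteq B(\fp')$. Indeed, put $\cO=B\cap\cO(\fp')$, and let $\fp\subseteq\fp'$ be a minimal prime of $J(\cO)$. An open subgroup of $H$ normalizes $\cO$, so $\fp$ has finite orbit. It is none of the $I_h$, because $\fp\ne I_n$ and $B(\fp)\ne\Q_p$.

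If $B$ is a field, take a point of $\fX$ whose image under $\pi$ is a $B$-stable line. It is fixed by an open subgroup of $B^\times$, and we let $\fp'$ be its kernel.

In the other case we use Weinstein's description of Lubin--Tate space at infinite level \cite[Section 2.7]{Weinstein}. As a formal scheme, it is the fiber product of the $n$-th power of the universal cover of $X_0$ with the infinite-level space of height one, along a multilinear alternating determinant map. The groups $\bS_n$ and $\mathrm{GL}_n(\Z_p)$ act on $n$-tuples in the natural way.

Let $C$ be a perfectoid field of characteristic $p$ containing $\overline\F_p$, and let $v\ne0$ be an element of $X_0(\fm_C)$. Choose a $\Z_p$-basis $v_1,\dots,v_c$ of $(B\cap\cO_D)v$, where $c=\dim B<n$. The tuple $(v_1,\dots,v_c,0,\dots,0)$ has determinant zero. Together with the closed point of the space of height one, it defines an $\cO_C$-point at infinite level. Each element of $B\cap\bS_n$ moves this point within its $\mathrm{GL}_n(\Z_p)$-orbit, and so fixes its image in $\Spf E_0$. That image is not the closed point, above which the tuple would be zero. We let $\fp'$ be its kernel.
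\end{proof}

\begin{corollary}\label{cor:primeheight}
Suppose that $n$ is prime and that no positive power of $\gamma\in\bS_n$ is central. Let $L=\Q_p(\log\gamma)$, a field of degree $n$. The primes with finite orbit under $\gamma$ are the $I_h$, together with the primes $\fp$ such that $p\notin\fp$ and $B(\fp)=L$.
\end{corollary}

\begin{proof}
Apply Corollary \ref{cor:periodic} to the closed subgroup generated by $\gamma$, which has $\fh=\Q_p\log\gamma\not\subseteq\Q_p$. It shows that the listed primes have finite orbits. Conversely, let $\fp\ne I_n$ have finite orbit. If $B(\fp)=\Q_p$, then $\fp$ is special and so equals $I_{h(\fp)}$. Otherwise \eqref{eq:constraint} shows that $p\notin\fp$ and that $B(\fp)$ is a field of degree $n$. This field has no nonzero $\Q_p$-derivations, so $\fh$ centralizes it. Hence $B(\fp)=L$.
\end{proof}

The additional primes in this corollary are the quasi-canonical lifts with multiplication by an order in $L$. We can now complete the proof of Theorem A.

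\begin{theorem}\label{thm:spc}
The surjection $\Per_H\to\Spc(\cC_H)$ is a homeomorphism if $\fh\supseteq[D,D]$ or $2p\ge n+\dim H$. If $4p\ge n^2+2n$, then one of these conditions holds for every $H$.
\end{theorem}

\begin{proof}
We check the hypothesis of Proposition \ref{prop:surjection}. If $\fh\supseteq[D,D]$, then by Corollary \ref{cor:optimal} we only have to realize the sets $V(I_h)$. These are the supports of the modules $E^{hH}\otimes F(h)$, where $F(h)$ is a finite spectrum of type $h$. If $2p\ge n+\dim H$, apply Proposition \ref{prop:realization}. The last claim follows from the bound $\dim H\le n^2/2$ in Lemma \ref{lem:small}.
\end{proof}

\end{document}
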